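# Siu's analyticity theorem for plurisubharmonic currents on arbitrary compact complex manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a positive current with $dd^cT\ge0$. We prove that on every compact complex manifold the upper level sets of its Lelong numbers are analytic and Siu's decomposition holds. This was known for $dd^c$-closed currents on compact Kähler manifolds. More generally, on any complex manifold, every compact component of a level set is analytic. Without compactness, the set of positive Lelong numbers is locally pluripolar and its Hausdorff dimension is an even integer. It need not lie locally in a proper analytic set, and our example answers a question of Dinh in the negative.

## 1. Introduction

Let $X$ be a complex manifold of dimension $n$ and $T$ a positive current of bidimension $(q,q)$, with $1\le q<n$. It is *plurisubharmonic* (psh) if $dd^cT\geq0$, and *pluriharmonic* if $dd^cT=0$. Such currents have Lelong numbers $\nu(T,x)$ [Sk, AB]. For $c>0$ put $E_c(T)=\{\nu(T,\cdot)\ge c\}$.

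### Previous results

Siu [Si] proved that $E_c(T)$ is analytic when $T$ is closed. For pluriharmonic currents this fails locally: multiply the current of integration on a submanifold by a nonconstant positive pluriharmonic function. The following was known.

- Dinh and Lawrence [DL] proved analyticity for psh currents when $E_c(T)$ is dense in the support of $T$.
- Vigny [Vi] reduced the compact Kähler case to bidegree $(1,1)$.
- Chiose and Toma [CT] obtained a Siu-type decomposition of pluriharmonic currents on compact surfaces.
- Dinh, Nguyen and Nguyên [DNN] proved Siu's theorem for pluriharmonic currents on compact Kähler manifolds. This is the strongest previous result that I know.

The proof in [DNN] uses Tosatti's duality theorem [To] to find a closed current whose Lelong numbers dominate those of $T$, so it depends on the Kähler hypothesis. Yet pluriharmonic currents are especially important on non-Kähler manifolds, where closed positive currents may be absent.

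### New results

**Theorem A.** *Let $X$ be any compact complex manifold and $T$ a positive psh current of bidimension $(q,q)$. For every $c>0$, the set $E_c(T)$ is analytic of dimension at most $q$. Moreover*
$$T=\sum_i\lambda_i[V_i]+T_0,$$
*where the $V_i$ are at most countably many irreducible analytic sets of dimension $q$, $\lambda_i>0$, and $T_0$ is positive psh with $\dim E_c(T_0)<q$ for all $c>0$. The current $T_0$ has no mass on Borel sets of $\sigma$-finite Hausdorff measure $\mathcal H^{2q}$.*

For example, on any compact complex manifold, a leaf charged by a harmonic current of a holomorphic foliation lies in a compact analytic set of the same dimension.

In fact only the level set needs to be compact.

**Theorem B.** *Let $T$ be a positive psh current on an arbitrary complex manifold $X$. Every compact connected component of $E_c(T)$ is analytic. The same holds for $\Psi^{-1}(E_c(T))$, for every holomorphic map $\Psi:M\to X$ from a complex manifold.*

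The next two statements describe the situation without compactness.

**Theorem C.** *Let $T$ be a positive psh current of bidimension $(q,q)$, $1\le q<n$, on an arbitrary complex manifold of dimension $n$.*

1. *If $c\ge0$ and $\{\nu(T,\cdot)>c\}$ is nonempty, this set has positive and $\sigma$-finite $\mathcal H^{2k}$-measure for some integer $0\le k\le q$.*
2. *The set $\{\nu(T,\cdot)>0\}$ is locally pluripolar.*

**Example D.** *There is a positive pluriharmonic current $T$ on the bidisc such that $\{\nu(T,\cdot)>0\}=E_1(T)$ and the germ of this set at $0$ lies in no proper analytic germ.*

Dinh [Di, §5] asked whether $\{\nu>0\}$ is analytic when the nonzero Lelong numbers are bounded away from zero. Example D shows that it need not be. It also shows that domination by a closed current, the key step of [DNN], fails locally.

### Method

For a closed current, Kiselman's Legendre transform [Ki] of a potential removes the singularities outside $E_c$. Our currents have no potentials. We replace the potential by a real $1$-form and the Legendre transform by a symplectic cut, in the spirit of [Le]. The resulting closed $2$-forms are not of type $(1,1)$, but their powers still have positive $(p,p)$-parts. Stokes' theorem then gives a finiteness lemma (§2), which implies a maximum principle (§3). In §4 we pass between currents and these $1$-forms, and in §5 we remove analytic sets one dimension at a time.

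The kernel in §4 is inspired by [Vi] and [DP]. Taking powers of an attenuated current goes back to Demailly [De1]. We use no $L^2$ estimates, and we do not use Siu's theorem or the results of [DNN] and [To].

### Conventions and standard facts

Let $d^c=i(\bar\partial-\partial)$, so that $d^cu=-du\circ J$. In coordinates, $\beta=dd^c|z|^2$. Positivity means weak positivity. For real $2$-forms, $F\succeq G$ means $F(v,Jv)\ge G(v,Jv)$ for all $v$, that is, $F^{1,1}\ge G^{1,1}$.

Fix a Hermitian metric and let $\|R\|$ denote the mass measure of a current. For positive $R$ of bidimension $(k,k)$ we use the trace measure, normalized so that $\|[Z]\|=\mathcal H^{2k}|_Z$, and put
$$\Theta(R,x)=\limsup_{r\to0}\frac{\|R\|(B(x,r))}{\pi^kr^{2k}/k!}.$$

**(F1)** [Sk, AB] If $R$ is positive psh, then $r^{-2k}\int_{B(x,r)}R\wedge\beta^k$ is nondecreasing in $r$. The measure $R\wedge(dd^c\log|z-x|^2)^k$ has finite mass on a punctured neighbourhood of $x$. The Lelong number is independent of coordinates and equals $\Theta(R,x)$.

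**(F2)** [Fe, 2.10.19] Let $A$ be a Borel set and $t>0$. If $\Theta(R,\cdot)\ge t$ on $A$, then $\|R\|(A)\ge t\mathcal H^{2k}(A)$. If $\Theta(R,\cdot)\le t$ on $A$, then $\|R\|(A)\le4^kt\mathcal H^{2k}(A)$.

**(F3)** (Lelong–Jensen and Crofton formulas; see [Sk] and [De2, Ch. III].) For a smooth $dd^c$-closed $(p,p)$-form $\Phi$ with $0<p<n$, the number $r^{-2(n-p)}\int_{B(x,r)}\Phi\wedge\beta^{n-p}$ is a fixed positive multiple of the average of $\int_{\Pi\cap B(x,r)}\Phi$ over complex $p$-planes $\Pi$ through $x$.

Finally, let $F=\alpha+\sigma+\bar\sigma$, with $\alpha\ge0$ of type $(1,1)$ and $\sigma$ of type $(2,0)$. We use the identity, familiar from Hermitian-symplectic geometry,
$$(F^j)^{j,j}=\sum_i\frac{j!}{(j-2i)!\,(i!)^2}\,\alpha^{j-2i}\wedge\sigma^i\wedge\bar\sigma^i.\tag{1.1}$$
Every term is positive and is nondecreasing in $\alpha$. In particular $(F^j)^{j,j}\ge\alpha^j$.

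## 2. Profiles and the finiteness lemma

Let $M$ be a complex manifold. For objects depending on a parameter $s<0$, a dot denotes $\partial/\partial s$, while $d$ and $d^c$ act on $M$.

**Definition 2.1.** A *profile* consists of a smooth real function $h(z,s)$ on $M\times(-\infty,0)$ and a smooth family $a(s)$ of real $1$-forms on $M$, with the following properties. Put $\eta=\dot a+d^ch$.

- **(P1)** $\dot h>0$, $\lim_{s\to0}h(z,s)=+\infty$, and $N(z)=\lim_{s\to-\infty}h(z,s)$ is finite.
- **(P2)** $|dh|\le Ce^{-s}$, locally uniformly on $M$.
- **(P3)** There is a Hermitian form $\omega$ on $M$ such that, for all $s$, all $v\in TM$ and all $\tau\in\mathbb R$,
$$\dot h\,\tau^2+\eta(v)\,\tau+(da+\omega)(v,Jv)\ge0.$$

We call $N$ a *Lelong function* and write $E_c=E_c(N)=\{N\ge c\}$. These sets are closed, since $N$ is upper semicontinuous.

The model for (P3) is $(h,a)=(\dot u,d^cu)$, where $u(z,s)$ is a psh function of $(z,s+i\theta)$. We show in §4 that $\nu(T,\cdot)$ is a Lelong function on relatively compact open sets.

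Positive multiples and holomorphic pull-backs of Lelong functions are Lelong functions. So is $N+\ell$ when $\ell$ is pluriharmonic, with profile $(h+\ell,\ a-s\,d^c\ell)$.

**Lemma 2.2.** *Let $\psi:M\to(-\infty,0)$ be smooth, let $c\in\mathbb R$, and put $H(z)=h(z,\psi(z))-c$. Then*
$$d\big(a(\psi)+H\,d^c\psi\big)+\omega\succeq H\,dd^c\psi .$$

*Proof.* We have $d(a(\psi))=da+d\psi\wedge\dot a$ and $dH=dh+\dot h\,d\psi$, with the right sides evaluated at $s=\psi$. The forms $dh\wedge d^c\psi$ and $d\psi\wedge d^ch$ have the same $(1,1)$-part. So we must show that
$$da+\omega+d\psi\wedge\eta+\dot h\,d\psi\wedge d^c\psi\succeq0.$$
Evaluate on $(v,Jv)$. Rotating $v$ in its complex line does not change the value, so assume $d\psi(v)=0$. The inequality is then (P3) with $\tau=-d\psi(Jv)$. ∎

**The cut at level $c$.** Let $g>0$ be a smooth function on $M$. By (P1), the equation
$$\big(h(z,\psi)-c\big)e^{\psi}=g(z)\tag{2.1}$$
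has a unique solution $\psi(z)<0$, and this solution is smooth. Put
$$H=h(\cdot,\psi)-c=ge^{-\psi},\qquad A_g=a(\psi)+e^{-\psi}d^cg.$$
Then $A_g=a(\psi)+Hd^c\psi+d^cH$, and
$$dd^cH\succeq H\,dd^c\log H=H\,dd^c\log g-H\,dd^c\psi.$$
Lemma 2.2 therefore gives
$$dA_g+\omega\succeq H\,dd^c\log g.\tag{2.2}$$

On $M\setminus E_c$, equation (2.1) also has a unique solution for $g=0$, and the implicit function theorem still applies. It defines a smooth form $A_0$ there. On any open subset of $M\setminus E_c$,
$$g\to0\text{ in }C^\infty_{\rm loc}\quad\Longrightarrow\quad A_g\to A_0\text{ in }C^\infty_{\rm loc}.\tag{2.3}$$
We write $A_\varepsilon$ when $g$ is the constant $\varepsilon$. The construction commutes with restriction to complex submanifolds.

**Lemma 2.3 (finiteness).** *Let $M\subset\mathbb C^m$ be open, $m\ge1$, and let $U\Subset M$ be open with $N<c$ on $\partial U$. Then $E_c\cap U$ is finite.*

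*More precisely, let $C_0\beta\ge\omega$ on $\overline U$ and put $F_g=dA_g+C_0\beta$. Let $\chi\in C_c^\infty(U)$ take values in $[0,1]$ and equal $1$ near $E_c\cap U$. Then*
$$I:=\lim_{\varepsilon\to0}\int\chi F_\varepsilon^m=-\int d\chi\wedge(A_0+C_0d^c|z|^2)\wedge F_0^{m-1},\tag{2.4}$$
*and there is $b_m>0$, depending only on $m$, such that for every $\delta>0$*
$$I\ge b_m\,\delta^m\,\#(E_{c+2\delta}\cap U).\tag{2.5}$$

*Proof.* By Stokes' theorem and (2.3), $\int\chi F_g^m$ tends to the right side of (2.4) whenever $g\to0$ smoothly near $\operatorname{supp}d\chi$.

Let $x_1,\dots,x_l$ be distinct points of $E_{c+2\delta}\cap U$. For small $t>0$ put $r=t^4$ and
$$g=t\prod_j\big(|z-x_j|^2+r^2\big)^{1/4}.$$
Then $\int\chi F_g^m\to I$ as $t\to0$. Since $\log g$ is psh, $F_g\succeq0$ on $U$ by (2.2).

We claim that $H\ge\delta$ on $B(x_j,r)$ for small $t$. On this ball $g\ge t^3/C$. If $H(z)<\delta$, then $e^{-\psi(z)}=H(z)/g(z)\le C\delta t^{-3}$, and (P2) gives
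$$H(z)\ge h(x_j,\psi(z))-c-Cr\delta t^{-3}\ge2\delta-C\delta t.$$
This is a contradiction for small $t$.

Thus $F_g\succeq\frac\delta4dd^c\log(|z-x_j|^2+r^2)$ on $B(x_j,r)$. By (1.1) and scaling, each of these disjoint balls contributes at least $b_m\delta^m$ to $\int\chi F_g^m$. The integrand is nonnegative elsewhere, so (2.5) follows.

Finally, the hypothesis on $\partial U$ persists at a slightly smaller level. Applying (2.5) at that level shows that $E_c\cap U$ is finite. ∎

## 3. A maximum principle

Let $N$ be a Lelong function on a manifold $M$ of dimension $n$, and let $0\le k\le n$. A *$k$-box* is a product of balls $W\times Y\subset\mathbb C^k\times\mathbb C^{n-k}$, relatively compact in a chart with coordinates $(w,y)$. It is *$c$-adapted* if $N<c$ on $\overline W\times\partial Y$. This condition is empty when $k=n$. A $c$-adapted box is also adapted at all larger levels and at slightly smaller ones.

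We say that $E_c$ is *$k$-thin at $x$* if $x$ lies in a $c$-adapted $k$-box, and *$k$-thin* if this holds at every point of $M$. It holds automatically at points outside $E_c$.

**Lemma 3.1.** *Let $W\times Y$ be a $c$-adapted $k$-box.*

*(a) The fibres of $E_c\cap(W\times Y)$ over $W$ have bounded finite cardinality. Every point of the box lies in arbitrarily small $c$-adapted $k$-boxes in the same coordinates.*

*(b) If $k\ge1$, the function*
$$u(w)=\max\Big(c,\ \max_{y\in\overline Y}N(w,y)\Big)$$
*equals almost everywhere a psh function $\tilde u$, and $c\le\tilde u\le u$.*

*(c) If $k\geq1$ and $\tilde u(w_0)<c'$, then $E_{c'}$ is $(k-1)$-thin at every point of $\{w_0\}\times Y$.*

*Proof.* (a) We may assume $k<n$. Apply Lemma 2.3 on the fibres, at a level slightly below $c$, with a single cutoff $\chi(y)$. The right side of (2.4) is continuous in $w\in\overline W$, so (2.5) gives a uniform bound. Since the fibres are finite, each point is the centre of arbitrarily small balls in its fibre whose boundaries miss $E_c$. Thickening these balls gives small adapted boxes.

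(b) The function $u$ is bounded and upper semicontinuous. Fix a complex line $L$ meeting $W$, and on $L\cap W$ put
$$u_L(w)=\limsup_{w'\to w,\ w'\in L\setminus\{w\}}u(w').$$
This function is upper semicontinuous and $u_L\le u$. Equality holds off a countable set, because for each rational $t$ the points with $u_L<t<u$ are isolated in $L\cap\{u>t\}$.

Let $\Delta\Subset L\cap W$ be a disc and $\ell$ a harmonic polynomial with $\ell>u$ on $\partial\Delta$. Then $\ell>c$ on $\overline\Delta$, so the Lelong function $N-\ell$ is negative on $\partial(\Delta\times Y)$. By Lemma 2.3 it is negative outside a finite subset of $\Delta\times Y$. Hence $u_L\le\ell$ on $\Delta$.

Taking the infimum over $\ell$, the value of $u_L$ at the centre is at most the mean of $u$ on $\partial\Delta$, which is also the mean of $u_L$. So $u_L$ is subharmonic. As this holds for all lines, Fubini's theorem gives $dd^cu\ge0$. The psh representative $\tilde u$ is the limit of the averages of $u$ on small balls, so $c\le\tilde u\le u$.

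(c) For almost every line $L$ through $w_0$ we have $u=\tilde u$ almost everywhere on $L\cap W$. The subharmonic functions $u_L$ and $\tilde u|_L$ then coincide, so $u=\tilde u$ on $L\cap W$ off a countable set. Hence there is a small disc $\Delta\subset L$ centred at $w_0$ with $u<c'$ on $\partial\Delta$.

Since $c'>c$, we have $N<c'$ on $\partial(\Delta\times Y)$. By Lemma 2.3, $E_{c'}\cap(\Delta\times Y)$ is finite. Around any point of $\{w_0\}\times Y$, choose a small ball in $\Delta\times Y$ whose boundary misses this set, and thicken it to a $(k-1)$-box. ∎

## 4. Passing between currents and profiles

In this section $1\le k<n=\dim M$. We need a class of currents that absorbs the errors caused by a non-closed Hermitian form.

Let $\mathcal C_k(M)$ consist of the positive currents $R$ of bidimension $(k,k)$ such that
$$dd^cR=P+\partial Q,$$
where $P$ is positive, $Q$ has order zero, and, locally uniformly in $x$ for small $r$,
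$$\|R\|(B(x,r))\le Cr^{2k},\qquad\|Q\|(B(x,r))\le Cr^{2k+2}.\tag{4.1}$$
Positive psh currents belong to this class by (F1).

**Lemma 4.1.** *Let $R\in\mathcal C_k(M)$ and let $Z$ be analytic of pure dimension $k$. If $\Theta(R,\cdot)\ge t>0$ on $Z$, then $R\ge t[Z]$.*

*Proof.* Near a regular point write $Z=\{y=0\}$. The psh functions $u_\varepsilon=\varepsilon^2\log(1+|y|^2/\varepsilon^2)$ tend to $0$ in $C^1$, and $dd^cR$ has order at most one. Integrating by parts, we get
$$\int\chi\,dd^cu_\varepsilon\wedge\beta^{k-1}\wedge R\to0$$
for every cutoff $\chi\ge0$. At points of $Z$ we have $dd^cu_\varepsilon=dd^c|y|^2$. Thus $\mathbf 1_ZR\wedge dd^c|y|^2\wedge\beta^{k-1}=0$.

It follows that the trace of $\mathbf 1_ZR$ for the metric $\beta+\lambda\,dd^c|y|^2$ is independent of $\lambda>0$. The trace of a positive current controls all its coefficients in an orthonormal coframe. Letting $\lambda\to\infty$, we see that $\mathbf 1_ZR$ annihilates every form containing a factor $dy_j$ or $d\bar y_j$.

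So along $Z_{\rm reg}$ the current $\mathbf 1_ZR$ is its trace measure times the unit tangent multivector of $Z$. By (F2), that measure is at least $t\mathcal H^{2k}|_Z$. ∎

**Proposition 4.2.** *Let $M'\Subset M$ be open. There is $\Lambda\ge1$ such that every $R\in\mathcal C_k(M)$ admits a Lelong function $N$ on $M'$ with*
$$\Lambda^{-1}\Theta(R,\cdot)\le N\le\Lambda\,\Theta(R,\cdot).$$
*If $R$ is psh, then $\nu(R,\cdot)$ itself is a Lelong function on $M'$.*

*Proof.* **Step 1: the kernel.** Use a partition of unity on $M\times M$ to glue the functions $|x-z|^2$, taken in charts near the diagonal, with the constant $1$ away from it. Call the result $\rho(z,x)$.

Near a diagonal point, $\rho$ is the squared norm of the holomorphic section $x-z$ for a smooth Hermitian metric on a trivial bundle. Elsewhere it is the squared norm of the section $1$ of a line bundle. Hence $\rho+|e^{s+i\theta}|^2$ is locally the squared norm of a holomorphic section of a Hermitian bundle pulled back from $M\times M$. The $dd^c$ of its logarithm is bounded below in terms of the curvature of that bundle.

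Put
$$r=e^s,\qquad D=(\rho+r^2)^{1/2},\qquad\varphi=\log D,\qquad f=\dot\varphi=r^2/D^2.$$
By the curvature bound there is a Hermitian form $\varpi$ on $M\times M$ such that, with $\kappa=dd^c\varphi+\varpi$, the form
$$\hat\kappa=\kappa+ds\wedge d^cf+df\wedge d\theta+\dot f\,ds\wedge d\theta$$
is a positive $(1,1)$-form on $M\times M\times\mathbb C$.

Choose $0\le\chi\in C_c^\infty(M)$ equal to $1$ near $\overline{M'}$. Let $\pi(z,x)=z$, and regard $\chi R$ as a current in the variable $x$. For a smooth form $\Phi$ on $M'\times M$, the form $\langle\Phi\rangle=\pi_*(\Phi\wedge\chi R)$ is smooth on $M'$. For $s\le0$ define
$$h_0=\langle f\kappa^k\rangle,\qquad\eta=2\langle d^cf\wedge\kappa^k\rangle,\qquad\gamma=\frac{\langle\kappa^{k+1}\rangle}{k+1},$$
$$\xi=\langle\dot f\kappa^k-k\,df\wedge d^cf\wedge\kappa^{k-1}\rangle.$$
The push-forward of $\hat\kappa^{k+1}\wedge\chi R/(k+1)$ is the positive $(1,1)$-form
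$$\gamma+\tfrac12ds\wedge\eta+\tfrac12(\eta\circ J)\wedge d\theta+\xi\,ds\wedge d\theta.$$
Evaluating it on $(v+\tau\partial_\theta,\ Jv-\tau\partial_s)$ gives
$$\xi\tau^2+\eta(v)\tau+\gamma(v,Jv)\ge0.\tag{4.2}$$

**Step 2: two identities.** Since $\dot\kappa=dd^cf$, integration by parts along the fibres gives
$$\dot h_0-\xi=\tfrac k2\langle dd^c(f^2)\wedge\kappa^{k-1}\rangle=\tfrac k2\,\pi_*\big(f^2\,dd^c(\kappa^{k-1}\wedge\chi R)\big).\tag{4.3}$$
For the $(n,n)$-current $S=\kappa^k\wedge\chi R$, the Leibniz rule gives
$$dd^cf\wedge S-2\big(d(d^cf\wedge S)\big)^{n+1,n+1}+dd^c(fS)=f\,dd^cS.$$
Pushing forward, we obtain
$$\dot\gamma-(d\eta)^{1,1}+dd^ch_0=\pi_*\big(f\,dd^c(\kappa^k\wedge\chi R)\big).\tag{4.4}$$

**Step 3: the errors.** A dyadic decomposition shows that, for $i>0$,
$$\mu(B(z,t))\le Ct^j\text{ for all }t\quad\Longrightarrow\quad\int D^{-j-i}\,d\mu(x)\le C'r^{-i},\tag{4.5}$$
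for measures $\mu$ on $\operatorname{supp}\chi$.

Both $f$ and $f^2$ are $O(r^2D^{-2})$. For $j\le k$, the form $\chi\kappa^j$ is $O(D^{-2k})$. Its images under $\partial$, $\bar\partial$ and $dd^c$ are $O(D^{-2k+2})$, because $d\kappa=d\varpi$ is smooth and $d\chi$ vanishes near the diagonal of $\overline{M'}$. In all these bounds, differentiating the coefficients once costs a factor $D^{-1}$.

Expand the right sides of (4.3) and (4.4). The terms containing $P$ are positive. In the terms containing $\partial Q$, $\partial R$ or $\bar\partial R$, integrate by parts once in $x$. All terms other than those containing $P$ are then bounded pointwise on $M'$ by
$$C\int_{\operatorname{supp}\chi}r^2D^{-2k-3}\,d\|Q\|+C\int_{\operatorname{supp}\chi}r^2D^{-2k-1}\,d\|R\|\le C_1r,$$
using (4.1) and (4.5). Thus, for a fixed Hermitian form $\omega_0$,
$$\dot h_0\ge\xi-C_1e^s,\qquad(d\eta)^{1,1}-dd^ch_0\le\dot\gamma+C_1e^s\omega_0.\tag{4.6}$$
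The same estimates give $0\le h_0\le C$ and $|dh_0|\le Ce^{-s}$.

**Step 4: the profile.** Set
$$h=h_0+C_1e^s-\frac1s,\qquad a(s)=-\int_s^0(\eta-d^ch_0)\,ds'.$$
Then $\dot a+d^ch=\eta$. By (4.6),
$$\dot h>\xi\ge0,\qquad da(s)\succeq\gamma(s)-\gamma(0)-C_1\omega_0.$$
So (4.2) gives (P3), with $\omega$ a large multiple of $\omega_0$. Conditions (P1) and (P2) also hold, and $N=\lim_{s\to-\infty}h_0$.

**Step 5: the value of $N$.** Fix $z$ and choose coordinates centred at $z$ with $\rho(z,x)=|x|^2+O(|x|^3)$. On the fibre $\{z\}\times M$, near $x=0$, the form $2^kf\kappa^k$ equals
$$\frac{r^4\,\beta^k}{(|x|^2+r^2)^{k+2}}+\frac{r^2|x|^{2k+2}\,(dd^c\log|x|^2)^k}{(|x|^2+r^2)^{k+2}}\tag{4.7}$$
up to an error $O(r^2D^{-2k-1})$. By (4.5), this error and the region away from $x=0$ contribute $O(r)$ to $h_0$.

The positive form (4.7) is $O(r^2D^{-2k-2})$, and it is at least $2^{-k-2}r^{-2k}\beta^k$ on $\{|x|\le r\}$. Integrating against $R$ and letting $r\to0$ gives the two-sided comparison with $\Theta(R,z)$. The constants do not depend on $R$ or on $z\in M'$.

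If $R$ is psh, the integral of the second term of (4.7) tends to $0$ by (F1) and dominated convergence. The integral of the first tends to a universal positive multiple of $\nu(R,z)$. Rescaling the profile gives $N=\nu(R,\cdot)$. ∎

**Proposition 4.3.** *Let $N$ be a Lelong function on $M$ such that $E_c$ is $k$-thin. Then there is $R\in\mathcal C_k(M)$, smooth outside $E_c$, with the following property: for every $c'>c$, the density $\Theta(R,\cdot)$ has a positive lower bound on each compact subset of $E_{c'}$.*

*Proof.* Put $p=n-k$. Using the cut at level $c$, define for $0<\varepsilon\le1$
$$G_\varepsilon=dA_\varepsilon+2\omega\succeq\omega,\qquad R_\varepsilon=(G_\varepsilon^p)^{p,p}\ge0.$$
On a $c$-adapted box $W\times Y$, choose $C_0$ with $C_0\beta\ge2\omega$ near its closure, and put $F_\varepsilon=dA_\varepsilon+C_0\beta$. This form is closed. By (1.1),
$$(G_\varepsilon^j)^{j,j}\le(F_\varepsilon^j)^{j,j}\le C(G_\varepsilon^j)^{j,j}.\tag{4.8}$$

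**Step 1: mass bounds.** Let $K$ be a compact subset of the box. Choose a cutoff $\chi\in C_c^\infty(Y)$ equal to $1$ near the projections to $Y$ of $K$ and of $E_c\cap(\overline W\times\overline Y)$.

For a linear map $L:\mathbb C^p\to\mathbb C^k$, let $\pi_L(w,y)=w-Ly$. If $L$ is small and $\Pi$ is a fibre of $\pi_L$ meeting $K$, then the part of $\Pi$ over $\overline Y$ lies in $W\times\overline Y$. By Stokes' theorem and (2.3), $\int_\Pi\chi F_\varepsilon^p$ is bounded independently of $\varepsilon$ and $\Pi$. Fubini's theorem then bounds $\int_KF_\varepsilon^p\wedge\pi_L^*dV$, where $dV$ is the volume form of $\mathbb C^k$.

As $L$ varies near $0$, the forms $\pi_L^*dV$ span all constant $(k,k)$-forms. Indeed, a linear functional vanishing on them vanishes, by real analyticity, on all decomposable positive forms, and those span. Hence $\int_KF_\varepsilon^p\wedge\beta^k\le C$.

Since $F_\varepsilon\succeq\omega$, formula (1.1) now gives local mass bounds for $(F_\varepsilon^j)^{j,j}$ for all $j\le p$. These forms are $dd^c$-closed, being the $(j,j)$-parts of closed $2j$-forms. By (F1) and (4.8),
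$$\|(G_\varepsilon^j)^{j,j}\|(B(x,r))\le Cr^{2(n-j)}\qquad(0\le j\le p),\tag{4.9}$$
locally uniformly in $x$ and uniformly in $\varepsilon$.

**Step 2: the torsion.** Comparing bidegrees gives $dd^cR_\varepsilon=\partial Q_\varepsilon$, where
$$Q_\varepsilon=2i\,(dG_\varepsilon^p)^{p,p+1}=4pi\Big(\bar\partial\omega\wedge(G_\varepsilon^{p-1})^{p-1,p-1}+\partial\omega\wedge(G_\varepsilon^{p-1})^{p-2,p}\Big).$$
By (4.9), the first term has mass $O(r^{2k+2})$ on $B(x,r)$.

The second term occurs only for $p\ge2$. Write $G_\varepsilon=\alpha+\sigma+\bar\sigma$ as in (1.1). Then $(G_\varepsilon^{p-1})^{p-2,p}$ is a linear combination of the forms $\alpha^l\sigma^j\bar\sigma^{j+1}$ with $l+2j=p-2$. The Hermitian form
$$(\zeta,\zeta')\mapsto i^{(n-l)^2}\alpha^l\wedge\zeta\wedge\overline{\zeta'}$$
on $(n-l,0)$-forms is semipositive. Apply the Cauchy–Schwarz inequality to $\zeta=\sigma^j\wedge dz_I$ and $\zeta'=\sigma^{j+1}\wedge dz_{I'}$, with $|I|=k+2$ and $|I'|=k$. This gives the pointwise bound
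$$|\alpha^l\sigma^j\bar\sigma^{j+1}|\le C\,|(G_\varepsilon^{p-2})^{p-2,p-2}|^{1/2}\,|(G_\varepsilon^p)^{p,p}|^{1/2}.$$
By (4.9), its mass on $B(x,r)$ is at most $C(r^{2k+4}r^{2k})^{1/2}=Cr^{2k+2}$.

Along a sequence $\varepsilon\to0$, both $R_\varepsilon$ and $Q_\varepsilon$ therefore converge weakly on $M$. The limit $R$ belongs to $\mathcal C_k(M)$, with $P=0$. It is smooth outside $E_c$ by (2.3).

**Step 3: the density.** Let $x\in K\cap E_{c+2\delta}$, and let $\Pi$ be one of the planes of Step 1 through $x$. By Lemma 2.3, $x$ is isolated in $E_c\cap\Pi$. Applying (2.5) on a small ball of $\Pi$ gives, for every small $r>0$,
$$\liminf_{\varepsilon\to0}\int_{\Pi\cap B(x,r)}F_\varepsilon^p\ge b_p\delta^p.$$
The directions of these planes fill an open subset of the Grassmannian that does not depend on $x\in K$. On all other planes the integral is nonnegative. By (F3), Fatou's lemma and (4.8),
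$$\|R\|(\overline{B(x,r)})\ge b\,\delta^pr^{2k},$$
with $b>0$ independent of $x$ and $r$. ∎

**Corollary 4.4.** *Let $0\le j\le n$. If $E_c$ is $j$-thin at $x$, then $E_c$ has finite $\mathcal H^{2j}$-measure near $x$.*

*Proof.* The case $j=n$ is trivial, and $j=0$ is Lemma 2.3. Otherwise take an adapted box around $x$ as the manifold. By Lemma 3.1(a), Proposition 4.3 applies on it at a level slightly below $c$. Conclude with (F2). ∎

## 5. Analyticity

**Lemma 5.1.** *Let $1\le k<n$. Suppose that $E_\lambda$ is $k$-thin and that $E_t$ is $(k-1)$-thin for every $t>\lambda$. Let $Z\subset E_\lambda$ be the closed set of points where $E_\lambda$ is not $(k-1)$-thin. Then $Z$ is empty or analytic of pure dimension $k$.*

*Proof.* By Corollary 4.4, the set $\{N>\lambda\}\cup(E_\lambda\setminus Z)$ is $\mathcal H^{2k}$-null. Let $W\times Y$ be a $\lambda$-adapted $k$-box meeting $Z$. Then for almost every $w\in W$,
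$$N(w,\cdot)\le\lambda\text{ on }\overline Y,\text{ with equality exactly at the points of }Z.\tag{5.1}$$

*The projection of $Z$ is onto and open.* The box is $c$-adapted for some $c<\lambda$. The function $\tilde u$ of Lemma 3.1 satisfies $\tilde u\le\lambda$ by (5.1). By Lemma 3.1(c), it equals $\lambda$ at the projection of any point of $Z$. The maximum principle gives $\tilde u\equiv\lambda$.

Thus $Z$ meets almost every fibre. Since $Z\cap(W\times Y)$ is proper over $W$, it meets every fibre. The same argument applies to arbitrarily small adapted boxes around points of $Z$, so the projection is open.

Let $l$ be the largest cardinality of a fibre, which is finite by Lemma 3.1(a). Let $W'$ be the set where it is attained. Over a point of $W'$, separate the $l$ points by disjoint adapted boxes $W_0\times Y_i$. Each fibre of each such box contains at least one point of $Z$, hence exactly one. So $W'$ is open, and over $W_0$ the set $Z$ consists of the graphs of continuous maps $g_i:W_0\to Y_i$.

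*The maps $g_i$ are holomorphic.* Let $\ell$ be the real part of a holomorphic polynomial in $(w,y)$. There is $c_1<\lambda$ such that $W_0\times Y_i$ is $c_1$-adapted for the Lelong function $N+\varepsilon\ell$, for all small $\varepsilon>0$. Let $u_\varepsilon$ be the corresponding function of Lemma 3.1(b). By (5.1) and upper semicontinuity,
$$\frac{u_\varepsilon(w)-\lambda}{\varepsilon}\longrightarrow\ell(w,g_i(w))$$
boundedly almost everywhere. Hence $\ell(w,g_i(w))$ is psh. Replacing $\ell$ by $-\ell$ shows that it is pluriharmonic.

For every component $g$ of $g_i$ we obtain $\partial\bar\partial g=\partial\bar\partial(w_1g)=0$. Therefore $dw_1\wedge\bar\partial g=0$, and $g$ is holomorphic.

*Extension over $W\setminus W'$.* We use the classical discriminant argument. Choose a linear form $\zeta$ separating the points of one fibre over $W'$. The function $\prod_{i\ne j}\zeta(g_i-g_j)$ is holomorphic on $W'$ and not identically zero. It tends to zero at $W\cap\partial W'$, where the fibres have fewer than $l$ points. By Radó's theorem, its extension by zero is holomorphic on $W$. So $W\setminus W'$ lies in a proper analytic subset.

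For every linear form $\zeta$, the function $\prod_i\zeta(y-g_i(w))$ is bounded, so it extends holomorphically to $W\times Y$. The common zero set of these functions is the closure of the part of $Z$ over $W'$. By openness of the projection, this closure is $Z\cap(W\times Y)$. ∎

**Proposition 5.2.** *Let $N$ be a Lelong function on $M$ and let $0\le k<n=\dim M$. If $E_c$ is compact and $k$-thin, it is contained in a compact analytic set of dimension at most $k$.*

*Proof.* We use induction on $k$. For $k=0$, the set is finite by Lemma 2.3.

Let $k\ge1$. Cover $E_c$ by finitely many adapted boxes, and take an open neighbourhood $U$ of $E_c$ that is relatively compact in their union. Choose $c_0<c$ such that the boxes are $c_0$-adapted and $N<c_0$ on $\partial U$. Replace $M$ by $U$. Then $K=E_{c_0}$ is compact, and it is $k$-thin by Lemma 3.1(a).

Proposition 4.3 gives $R\in\mathcal C_k(M)$, smooth outside $K$, with $\Theta(R,\cdot)\ge b>0$ on $E_c$. Fix an open set $M'$ with $K\subset M'\Subset M$. Let $\Lambda$ be the constant of Proposition 4.2, and put $t_0=b/\Lambda$ and $\mu=b/\Lambda^2$.

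Suppose that we have found $j\ge0$ nonempty compact analytic sets $Z_1,\dots,Z_j\subset K$ of pure dimension $k$, not necessarily distinct, such that
$$R'=R-\mu\big([Z_1]+\dots+[Z_j]\big)\ge0.$$
Then $R'\in\mathcal C_k(M)$. Let $N'$ be its Lelong function on $M'$ from Proposition 4.2. It vanishes outside $K$, where $R'$ is smooth. So $E_t(N')$ is compact and $k$-thin for every $t>0$. Moreover,
$$E_c(N)\subset Z_1\cup\dots\cup Z_j\cup E_{t_0}(N').$$
If $E_{t_0}(N')$ is $(k-1)$-thin, the induction hypothesis finishes the proof.

Otherwise, consider the set of $t>0$ for which $E_t(N')$ is $(k-1)$-thin. It contains all large $t$, it is stable under increasing $t$, and it is open by compactness of $K$. So it is an interval $(\lambda,\infty)$ with $\lambda\ge t_0$.

Lemma 5.1 gives a nonempty compact analytic set $Z_{j+1}\subset K$ of pure dimension $k$ on which $N'\ge t_0$. On this set $\Theta(R',\cdot)\ge\mu$. By Lemma 4.1, $R'\ge\mu[Z_{j+1}]$, and we can repeat the argument with $j+1$ sets.

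By (F1) and compactness of $K$, the volumes of the $Z_i$ have a uniform positive lower bound. Since $\|R\|(K)<\infty$, the process stops after finitely many steps. ∎

**Theorem 5.3.** *If $N$ is a Lelong function on a complex manifold $M$ and $E_c$ is compact, then $E_c$ is analytic.*

*Proof.* We use induction on $n=\dim M$, the case $n=0$ being trivial. After shrinking $M$ around $E_c$, we may assume that $E_{c_0}$ is compact for some $c_0<c$. Only finitely many components of $M$ meet $E_c$, so we may also assume that $M$ is connected.

By Lemma 3.1(b) with $k=n$, the function $\max(N,c_0)$ equals almost everywhere a psh function $\tilde u$ with $c_0\le\tilde u\le\max(N,c_0)$. This function equals $c_0$ outside a compact set. So it attains its maximum and is constant.

If the constant is at least $c$, then $E_c=M$. Otherwise $E_c$ is $(n-1)$-thin by Lemma 3.1(c). By Proposition 5.2, it lies in a compact analytic set of dimension less than $n$. Let $\Psi_i:M_i\to M$ be resolutions of the finitely many irreducible components of that set. Then
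$$E_c=\bigcup_i\Psi_i\big(E_c(N\circ\Psi_i)\big).$$
This set is analytic by the induction hypothesis and Remmert's proper mapping theorem. ∎

**Proof of Theorem B.** Let $K$ be a compact component of the closed set $E=\Psi^{-1}(E_c(T))$. A compact component of a locally compact Hausdorff space has a compact open neighbourhood. So there is an open set $U\Subset M$ containing $K$ with $E\cap\partial U=\emptyset$. By Proposition 4.2, $\nu(T,\cdot)\circ\Psi$ is a Lelong function on $U$. By Theorem 5.3, $E\cap U$ is analytic, and hence so is its component $K$. ∎

**Proof of Theorem A.** Proposition 4.2, with $M'=M=X$, and Theorem 5.3 show that $E_c(T)$ is analytic. It has finite $\mathcal H^{2q}$-measure by (F2), so its dimension is at most $q$.

Let $V_i$ be the distinct $q$-dimensional irreducible components of the sets $E_{1/m}(T)$, $m\geq1$. Put $\lambda_i=\inf_{V_i}\nu(T,\cdot)>0$. By analyticity of the level sets, $\nu(T,\cdot)=\lambda_i$ on $V_i$ outside a countable union of proper analytic subsets.

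Lemma 4.1 gives $T\ge\lambda_i[V_i]$. The currents $[V_i]$ are mutually singular, so $T_0=T-\sum\lambda_i[V_i]$ is positive. Also $dd^cT_0=dd^cT\geq0$. Hence $E_c(T_0)$ is analytic. It lies in $E_c(T)$ and contains no $V_i$, so its dimension is less than $q$.

In particular $\nu(T_0,\cdot)$ is bounded and vanishes outside an $\mathcal H^{2q}$-null set. By (F2), $T_0$ has no mass on Borel sets of $\sigma$-finite $\mathcal H^{2q}$-measure. ∎

## 6. The local picture

Write $N=\nu(T,\cdot)$. It is locally a Lelong function by Proposition 4.2.

**Proof of Theorem C(1).** Let $k\geq0$ be the least integer such that $E_t$ is $k$-thin for all $t>c$. By Corollary 4.4, $\{N>c\}$ has $\sigma$-finite $\mathcal H^{2k}$-measure.

Suppose this measure is zero. Then $k\ge1$, since the set is nonempty. For $c<t<t'$ and any $t$-adapted $k$-box, the function $\tilde u$ of Lemma 3.1 is identically $t$. By Lemma 3.1(c), $E_{t'}$ is $(k-1)$-thin. This contradicts the choice of $k$.

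Finally, $k\le q$ because each $E_t$ with $t>0$ has locally finite $\mathcal H^{2q}$-measure. ∎

**Proof of Theorem C(2).** Work on a coordinate ball $\Omega$ with a profile $(h,a)$ for $N$. Note that $h\ge N\ge0$.

*Claim.* Let $S$ be a closed positive current of bidimension $(1,1)$ on $\Omega$ with $N=0$ almost everywhere for $\|S\|$. If $v$ is a bounded psh function, then $N=0$ almost everywhere for $dd^cv\wedge S$.

By taking a maximum with a suitable quadratic function, we can keep $v$ unchanged on any given smaller ball and arrange that $v-C_0|z|^2$ is constant outside a compact set $K\subset\Omega$. Subtracting a constant from $v-C_0|z|^2$ gives a function $v_0$ with $-C_1\le v_0\le-1$, equal to a constant $-b$ outside $K$.

Take $0\le\chi\in C_c^\infty(\Omega)$ equal to $1$ near $K$, and put
$$\Gamma(s)=\int\chi^2(da(s)+\omega)\wedge S\ge0,\qquad m(s)=\int_{\operatorname{supp}\chi}h(\cdot,s)\,d\|S\|.$$
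By hypothesis, $m(s)\to0$ as $s\to-\infty$. Since $S$ is closed and $\dot a=\eta-d^ch$,
$$\dot\Gamma=-\int d(\chi^2)\wedge\eta\wedge S-\int h\,dd^c(\chi^2)\wedge S.$$
Condition (P3) gives $\eta(\zeta)^2\le4\dot h\,(da+\omega)(\zeta,J\zeta)$ for all tangent vectors $\zeta$. By Cauchy–Schwarz, $|\dot\Gamma|\le C(\Gamma\dot m)^{1/2}+Cm$.

For $s<s_0<0$, the maximum $\Gamma^*$ of $\Gamma$ on $[s,s_0]$ therefore satisfies
$$\Gamma^*\le\Gamma(s_0)+C\big(\Gamma^*|s|\,m(s_0)\big)^{1/2}+C|s|\,m(s_0).$$
Letting first $s$ and then $s_0$ tend to $-\infty$, we get $\Gamma(s)=o(|s|)$.

Assume for the moment that $v$ is smooth. Apply Lemma 2.2 with $c=0$ and $\psi=Lv_0$, for $L>0$. The form $a(\psi)+Hd^c\psi$ equals $a(-bL)$ outside $K$. Integrating against $\chi^2S$ gives
$$L\int\chi^2H\,dd^cv_0\wedge S\le\Gamma(-bL).$$
Since $h(\cdot,-C_1L)\le H\le h(\cdot,-L)$, it follows that
$$\int\chi^2h(\cdot,-C_1L)\,dd^cv\wedge S\le\frac{\Gamma(-bL)}L+Cm(-L).$$
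This inequality extends to bounded $v$ by convolution, because the weight on the left is continuous. Using $N\le h$ and letting $L\to\infty$ proves the claim.

Since $q<n$, we have $N=0$ Lebesgue almost everywhere. Apply the claim successively to $S=(dd^cv)^j\wedge\beta^{n-1-j}$ for $j=0,\dots,n-1$. We find that $(dd^cv)^n$ has no mass on $\{N>0\}$, for every bounded psh function $v$. Thus compact subsets of $E_c\cap\Omega$, $c>0$, have Monge–Ampère capacity zero. Such sets, and countable unions of them, are pluripolar [BT]. ∎

**Construction of Example D.** On the unit bidisc, with coordinates $x=(w,y)$, let $V=\{y=0\}$ and $x_j=(2^{-j},e^{-j^3})$. Put
$$v=C+\sum_{j\ge1}j^{-3}\log|x-x_j|.$$
On $V$, each term of the sum is at least $-1$. At any point of $V$, all but at most one index satisfy $|w-2^{-j}|\ge2^{-j-2}$. Since $\sum(j+2)j^{-3}<\infty$, we can choose $C$ so that $v\ge1$ on $V$. Define
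$$T=\frac1{2\pi}\big(v\,dd^c\log|y|-\log|y|\,dd^cv\big)=v[V]+\frac1{2\pi}\log\frac1{|y|}\,dd^cv.$$

The series defining $T$ converges in mass, because $|x|^{-2}\in L^{3/2}_{\rm loc}(\mathbb C^2)$ and $\log|y|\in L^3_{\rm loc}(\mathbb C^2)$. The current is positive. It is $dd^c$-closed term by term: near every point, one of $\log|x-x_j|$ and $\log|y|$ is smooth, and the two contributions to $dd^c$ cancel.

We have $\nu(T,\cdot)\ge1$ on $V$ and $\nu(T,x_j)=j^{-3}\cdot j^3=1$. Elsewhere $T$ is smooth. Thus
$$\{\nu(T,\cdot)>0\}=E_1(T)=V\cup\{x_j:j\ge1\}.$$
A nonzero holomorphic germ at $0$ has the form $y^lF$ with $F(w,0)\not\equiv0$. For large $j$, we have $F(x_j)=F(2^{-j},0)+O(e^{-j^3})\ne0$. So no nonzero holomorphic germ vanishes on $E_1(T)$. ∎

## References

- **[AB]** L. Alessandrini, G. Bassanelli, *Lelong numbers of positive plurisubharmonic currents*, Results Math. 30 (1996).
- **[BT]** E. Bedford, B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).
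- **[CT]** I. Chiose, M. Toma, *Positive currents on non-Kählerian surfaces*, Math. Res. Lett. 30 (2023).
- **[De1]** J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).
- **[De2]** J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.
- **[DP]** J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).
- **[Di]** T.-C. Dinh, *Polynomial hulls and positive currents*, arXiv:math/0206308.
- **[DL]** T.-C. Dinh, M. G. Lawrence, *Polynomial hulls and positive currents*, Ann. Fac. Sci. Toulouse Math. 12 (2003).
- **[DNN]** T.-C. Dinh, D.-B. Nguyen, V.-A. Nguyên, *Siu's analyticity theorem for positive pluriharmonic currents*, arXiv:2606.29680.
- **[Fe]** H. Federer, *Geometric Measure Theory*, Springer, 1969.
- **[Ki]** C. O. Kiselman, *Attenuating the singularities of plurisubharmonic functions*, Ann. Polon. Math. 60 (1994).
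- **[Le]** E. Lerman, *Symplectic cuts*, Math. Res. Lett. 2 (1995).
- **[Si]** Y.-T. Siu, *Analyticity of sets associated to Lelong numbers and the extension of closed positive currents*, Invent. Math. 27 (1974).
- **[Sk]** H. Skoda, *Prolongement des courants, positifs, fermés de masse finie*, Invent. Math. 66 (1982).
- **[To]** V. Tosatti, *Transcendental Morse inequality on Kähler manifolds*, arXiv:2608.30153.
- **[Vi]** G. Vigny, *Lelong–Skoda transform for compact Kähler manifolds and self-intersection inequalities*, J. Geom. Anal. 19 (2009).
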